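# Genus one two-bridge knots in the topological concordance group

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the subgroup of the topological concordance group generated by the genus one two-bridge knots, and its image in the topological rational concordance group. In particular, all twist knots other than the unknot, the figure-eight knot and the stevedore knot are linearly independent in both groups. The proof combines an exact formula for the metabelian von Neumann ρ-invariants of these knots with a new obstruction: under a square-free hypothesis, the metabelian ρ-invariants in a slice connected sum must cancel in pairs.

## 1. Introduction

Let $\mathcal C$ be the topological concordance group. A knot is *rationally slice* if it bounds a locally flat disc in a topological rational homology 4-ball. Let $\mathcal C_{\mathbb Q}$ be the quotient of $\mathcal C$ by such knots.

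For nonzero integers $a,b$, the double twist knot $K(a,b)$ is the boundary of a plumbing of two unknotted annuli with framings $a$ and $b$. These are exactly the two-bridge knots of genus one. The Seifert matrix and Alexander polynomial are
$$\begin{pmatrix}a&1\\0&b\end{pmatrix},\qquad \Delta_n(t)=nt^2+(1-2n)t+n,\quad n=ab .$$
These knots are invertible, $K(a,b)=K(b,a)$, and $-K(a,b)=K(-a,-b)$. The knot $K(a,1-a)$ is ribbon, since the curve $(1,-1)$ on its Seifert surface is unknotted with framing zero. The knot $K(a,-a)$ is rationally slice [Cha].

The twist knots are $T_n=K(n,1)$, indexed as in [D1]. Thus $T_0$ is the unknot, $T_{-1}$ is the figure-eight knot and $T_{-2}$ is the stevedore knot.

Let $M_K$ be the zero surgery on $K$, let $\pi=\pi_1M_K$, and let $\mathcal A(K)$ be the rational Alexander module. The von Neumann ρ-invariants of $M_K$ for $\pi/\pi'$ and $\pi/\pi''$ are denoted $\rho^0(K)$ and $\rho^1(K)$. For $f\in\mathbb Q[t^{\pm1}]$, let $\rho^1_f(K)$ be the ρ-invariant for the quotient of $\pi$ by $\ker(\pi'\to\mathcal A(K)/f\mathcal A(K))$. It equals $\rho^0(K)$ if $f$ is coprime to $\Delta_K$, and $\rho^1(K)$ if $\Delta_K$ divides $f$. If each irreducible factor of $f$ divides $\Delta_K$ at most once, it is the localized invariant of [D1]. Put
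$$\delta_f=\rho^1_f-\rho^0,\qquad \bar f(t)=f(t^{-1}).$$

### Previous results

Davis [D1, Theorem 4.1] proved that $\sum\rho^1_p(K_i)=0$ when $p$ is symmetric and $\#K_i$ is a slice sum of $p$-anisotropic knots. By estimating $\rho^1$, he deduced that the knots $T_{-x^2-x-1}$, $x\ge2$, are independent in $\mathcal C$. The strongest related results that I know are the following.

* Davis [D2], extending Tamulis [T], proved that the twist knots of algebraic order two are independent in $\mathcal C$, with the possible exceptions $-n=1,11,16,29,36,38,51,55,61,66,83,101$. Livingston and Naik [LN] treated families of algebraic order four.
* S.-G. Kim [K], extending Casson–Gordon [CG] and Jiang, proved that the algebraically slice twist knots other than $T_0,T_{-2}$ are independent in $\mathcal C$. He also proved this for all but finitely many algebraically slice twisted doubles of any knot.
* Iltgen [I] proved that each twist knot other than $T_0,T_{-1},T_{-2}$ has positive stable 4-genus, and hence infinite order.
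* Lee [L] determined which twist knots are topologically rationally slice, except for $-n=2^2,\dots,8^2$.
* In the *smooth* category, Donaldson's theorem gives more. Lisca [Lis] treated sums of two-bridge knots. Lee [L] showed that each $K(a,b)$ with $|a+b|\ge2$ has infinite order in the smooth rational concordance group. These methods do not apply to locally flat discs.

### New results

**Theorem 1.** *The knots $K(a,b)$ with $a\le b$, $ab\neq0$ and $a+b\ge2$ are linearly independent in $\mathcal C_{\mathbb Q}$. In particular, so are the twist knots $T_n$ with $n\ne0,-1,-2$.*

*The subgroup of $\mathcal C$ generated by all genus one two-bridge knots is*
$$\bigoplus_{a\le b,\ a+b\ge2}\mathbb Z\cdot K(a,b)\ \oplus\ \bigoplus_{a\ge1}(\mathbb Z/2)\cdot K(a,-a).$$
*Hence a connected sum of such knots is topologically slice if and only if it is ribbon.*

The first ingredient replaces the estimates of [D1, D2] by exact values.

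**Theorem 2.** (i) *For all nonzero $a,b$,*
$$\rho^1(K(a,b))=\frac13\Big(a+\frac1a+b+\frac1b\Big).$$

(ii) *Suppose $\Delta_{ab}$ is reducible, so that $-ab=m(m+1)$ with $m\ge1$. Take $a>0>b$, and write $a=a_1a_2$ and $-b=b_1b_2$ with positive integers satisfying $a_1b_1=m$ and $a_2b_2=m+1$. For either linear factor $p$ of $\Delta_{ab}$,*
$$\rho^1_p(K(a,b))=\frac13\Big(a_1-\frac1{a_1}\Big)\Big(a_2-\frac1{a_2}\Big)-\frac13\Big(b_1-\frac1{b_1}\Big)\Big(b_2-\frac1{b_2}\Big).$$

Thus $\rho^1(T_n)=(n+1)^2/(3n)$. Question 1 of [D1] asks whether $\rho^1(T_{-3})$ vanishes; its value is $-4/9$. Theorem 1 completes the programme proposed in Question 2 of [D1].

Many double twist knots share an Alexander polynomial. The single linear equation of [D1] cannot prove their independence: for example, it is satisfied by $K(-1,10)-3K(-2,5)$. The second ingredient removes this difficulty. Call $K$ *$p$-essential* if $\delta_p(K)\neq0$ and $\delta_{\bar p}(K)\ne0$. This forces $p\mid\Delta_K$.

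**Theorem 3.** *Let $p\in\mathbb Q[t^{\pm1}]$ be irreducible, not necessarily symmetric. Suppose that $K_1\#\cdots\#K_N$ is rationally slice and that $p^2\nmid\Delta_{K_i}$ for all $i$. Then $\sum\rho^0(K_i)=0$, and the indices of the $p$-essential summands can be partitioned into pairs $\{i,j\}$ such that*
$$\delta_f(K_i)=-\delta_f(K_j)\qquad\text{for } f=p,\ \bar p,\ p\bar p .$$

For symmetric irreducible $p$ and knots with $p^2\nmid\Delta_{K_i}$, this implies Davis's equation. (His theorem also allows anisotropic modules with repeated factors, which we do not treat.) We also obtain a uniform version of Kim's theorem on doubles.

**Corollary 4.** *For every knot $J$, the twisted doubles $D_n(J)$, $n\neq0$, are linearly independent in $\mathcal C_{\mathbb Q}$ after at most two of them are removed.*

The number two is sharp, as the unknot $J$ shows.

## 2. Standard facts

We use the following facts. See [COT1, §5] and [D1, §2] for the definitions.

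**(F1)** The invariant $\rho(Y,\phi)$ depends only on the closed oriented 3-manifold $Y$ and on $\ker\phi$. It changes sign with the orientation. If $Z$ is a compact oriented topological 4-manifold with $\partial Z=\bigsqcup Y_i$, and $\phi:\pi_1Z\to\Gamma$ is a homomorphism, then
$$\sum\rho(Y_i,\phi)=\sigma^{(2)}(Z,\phi)-\sigma(Z).$$

**(F2)** If $H_2(\partial Z;\mathcal N\Gamma)\to H_2(Z;\mathcal N\Gamma)$ has cokernel of von Neumann dimension zero, then $\sigma^{(2)}(Z,\phi)=0$. A circle or torus is $L^2$-acyclic, meaning that all its $L^2$-Betti numbers vanish, if its fundamental group has infinite image in $\Gamma$.

**(F3)** Let $Y$ be surgery on an oriented framed link $L\subset S^3$ whose linking matrix $A$ has zero row sums. Let $\psi:\pi_1Y\to\mathbb Z$ send every meridian to $1$. Then
$$\rho(Y,\psi)=\int_{S^1}\sigma_L-\operatorname{sign}A,$$
where $\sigma_L$ is the Levine–Tristram signature and the circle has measure one. This is the formula of [CG, Lemma 3.1], averaged over the circle. In particular $\rho^0(K)=\int\sigma_K$ [COT2, Proposition 5.1].

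**(F4)** For the positive torus link $T(r,s)$ and $0<\theta<1$, Brieskorn's formula reads
$$\sigma_{T(r,s)}(e^{2\pi i\theta})=\sum_{j=1}^{r-1}\sum_{k=1}^{s-1}\operatorname{sgn}\sin\pi\Big(\theta+\frac jr+\frac ks\Big).$$
It holds for links as well as knots, because the Seifert form is a tensor product [S] which diagonalizes over $\mathbb C$ with entries $-(1-e^{2\pi ij/r})(1-e^{2\pi ik/s})$. The $(j,k)$ term has integral $2|j/r+k/s-1|-1$. For coprime $r,s$, the sum is known [Co] to be
$$\rho^0(T(r,s))=-\tfrac13(r-1/r)(s-1/s).\tag{1}$$
For $r=s=a$, the identity $\sum_{j,k=1}^{a-1}|j+k-a|=a(a-1)(a-2)/3$ gives
$$\int_{S^1}\sigma_{T(a,a)}=-\tfrac13(a^2-1).\tag{2}$$

## 3. Proof of Theorem 3

We use the 4-manifold of [D1, §4.2], but with a whole family of coefficient systems. Separating polynomials is in the spirit of [KK]. Choosing metabolizer vectors by their supports is familiar from Casson–Gordon arguments such as [LN].

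**Step 1: the 4-manifold.** Put $K=\#K_i$ and $M_i=M_{K_i}$. Let $E$ be the exterior of a slice disc for $K$ in a rational homology ball. The inclusion of a meridian in $E$ is a rational homology equivalence.

Join the manifolds $M_i\times[0,1]$ consecutively along neighbourhoods of meridians. This gives a cobordism from $\bigsqcup M_i$ to $M_K$. Cap it with $E$ to get $W$, with $\partial W=\bigsqcup M_i$. All the meridians are conjugate in $\pi_1W$. By Mayer–Vietoris, a meridian is a basis of $H_1(W;\mathbb Q)$, and $H_2(W;\mathbb Q)$ is carried by $\partial W$. So $\sigma(W)=0$.

Let $\phi$ be a homomorphism from $\pi_1W$ to a poly-(torsion-free abelian) group $\Gamma$ that is nontrivial on a meridian. The meridians, the $M_i$, $M_K$ and $E$ are acyclic over the skew field of fractions of $\mathbb Q\Gamma$ [COT1, Propositions 2.10 and 2.11]. By Mayer–Vietoris, so is $W$. Hence $\sigma^{(2)}(W,\phi)=0$ and
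$$\sum_i\rho(M_i,\phi)=0.\tag{3}$$

Apply this to $\varepsilon:\pi_1W\to H_1(W)/\text{torsion}=\mathbb Z$, which sends each meridian to some $c\ge1$. We get $\sum\rho^0(K_i)=0$. We also see that $H_*(W;\Lambda)$ is torsion, where $\Lambda=\mathbb C[t^{\pm1}]$ is the coefficient system given by $\varepsilon$.

**Step 2: duality.** Give $\Lambda$ the $\mathbb C$-linear involution $t\mapsto t^{-1}$. The module $B=\mathbb C(t)/\Lambda$ is divisible, hence injective. Let
$$P=\ker\big(H_1(\partial W;\Lambda)\to H_1(W;\Lambda)\big).$$
Then $P=P^\perp$ for the Blanchfield form of $\partial W$. Indeed, since all the homology is torsion, duality identifies the boundary map $H_2(W,\partial W;\Lambda)\to H_1(\partial W;\Lambda)$ with the restriction
$$\operatorname{Hom}(H_1(W;\Lambda),B)\to\operatorname{Hom}(H_1(\partial W;\Lambda),B).$$
The first map has image $P$. By injectivity of $B$, the image of the second consists of all homomorphisms vanishing on $P$.

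Let $I=\{i:p\mid\Delta_{K_i}\}$, which we may assume is nonempty. Choose $\zeta\in\mathbb C^*$ with $p(\zeta^c)=0$. We have $\zeta\neq\zeta^{-1}$, because Alexander polynomials of knots do not vanish at $\pm1$.

The module $H_1(M_i;\Lambda)$ is obtained from $\mathcal A(K_i)$ by extending scalars along $t\mapsto t^c$, so it has order $\Delta_{K_i}(t^c)$. Its $(t-\zeta^{\pm1})$-primary part $L_i^\pm$ is therefore one-dimensional for $i\in I$, and zero otherwise. The Blanchfield form is an orthogonal sum over $i$, and it pairs $L_i^+$ perfectly with $L_i^-$. Choose dual bases of these lines.

Let $U^\pm\subset\mathbb C^I$ be the space of linear functionals on $\bigoplus_iL_i^\pm$ that vanish on the corresponding primary part of $P$. Since $P=P^\perp$,
$$U^+\text{ and }U^-\text{ are each other's annihilators under }u\cdot v=\textstyle\sum u_iv_i.\tag{4}$$

**Step 3: a family of equations.** Fix $u\in U^+$ and $v\in U^-$. Project to the two primary parts and apply $u$ and $v$. This gives a $\Lambda$-homomorphism
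$$H_1(\partial W;\Lambda)\to\Lambda/(t-\zeta)\oplus\Lambda/(t-\zeta^{-1})\subset B.$$
It kills $P$, so it extends to $h:H_1(W;\Lambda)\to B$. Choose $g_0$ with $\varepsilon(g_0)=1$, and define
$$\phi:\pi_1W\to B\rtimes\mathbb Z,\qquad \phi(g)=\big(h[gg_0^{-\varepsilon(g)}],\,\varepsilon(g)\big).$$
Its image is poly-(torsion-free abelian), so (3) applies.

For $i\in I$, the map $\mathcal A(K_i)\to L_i^+$ is nonzero and kills $p\mathcal A(K_i)$. Since $\mathcal A(K_i)/p\mathcal A(K_i)$ is a simple module, the kernel is exactly $p\mathcal A(K_i)$. Likewise the kernel of the map to $L_i^-$ is $\bar p\mathcal A(K_i)$. The intersection of these kernels is $p\bar p\mathcal A(K_i)$. This is true also for symmetric $p$, since then $p^2\mathcal A(K_i)=p\mathcal A(K_i)$.

These kernels determine $\rho(M_i,\phi)$ by (F1). For $i\notin I$ we have $\rho(M_i,\phi)=\rho^0(K_i)$. Subtracting $\sum\rho^0(K_i)=0$ from (3) gives
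$$\sum_{u_i\ne0,\ v_i=0}\delta_p(K_i)+\sum_{u_i=0,\ v_i\ne0}\delta_{\bar p}(K_i)+\sum_{u_i\ne0,\ v_i\neq0}\delta_{p\bar p}(K_i)=0.\tag{5}$$

**Step 4: linear algebra.** Let $K_i$ be $p$-essential. If the $i$th coordinate vanished on $U^+$, then the basis vector $e_i$ would lie in $U^-$. Equation (5) for $(0,e_i)$ would then give $\delta_{\bar p}(K_i)=0$. So the $i$th coordinate is a nonzero functional on $U^+$, and symmetrically on $U^-$.

Let $S^\pm(i)$ be the set of $j\in I$ such that, on $U^\pm$, the $j$th coordinate is a nonzero multiple of the $i$th. Take a generic vector of $U^+$ and a generic vector of $U^+\cap\{u_i=0\}$. The support of the second is the support of the first with $S^+(i)$ removed. Subtracting the two equations (5), with $v=0$, gives
$$\sum_{j\in S^+(i)}\delta_p(K_j)=0.$$
Hence $S^+(i)\neq\{i\}$. Symmetrically, $S^-(i)\ne\{i\}$.

Take any $j\in S^+(i)\setminus\{i\}$ and any $k\in S^-(i)\setminus\{i\}$. By (4), the two proportionality relations are a vector $v\in U^-$ with support $\{i,j\}$ and a vector $u\in U^+$ with support $\{i,k\}$. Since $u\cdot v=0$, we must have $j=k$. As $j$ and $k$ were arbitrary,
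$$S^+(i)=S^-(i)=\{i,j\}.$$
Equation (5) for $(u,0)$, $(0,v)$ and $(u,v)$ now gives $\delta_f(K_i)+\delta_f(K_j)=0$ for $f=p,\bar p,p\bar p$. In particular $K_j$ is $p$-essential. Since $S^+(j)=S^+(i)$, its partner is $i$. ∎

## 4. Proof of Theorem 2(i)

We cut $M_{K(a,b)}$ along tori that are $L^2$-acyclic. The method is modelled on Meyer's signature cocycle for torus bundles [M], with rational monodromy in place of integral monodromy.

### 4.1 Blocks and words

Let $T=\mathbb R^2/\mathbb Z^2$ and $H=H_1(T;\mathbb Q)$, with standard basis $x,y$ and intersection number $x\cdot y=1$. A *letter* is a pair $(c,a)$, where $c\in H_1(T;\mathbb Z)$ is primitive and $a$ is a nonzero integer.

The *block* $C(c,a)$ is obtained from $T\times[0,1]$ by surgery on a straight circle of class $c$ in $T\times\{1/2\}$ that misses the base point of $T$. The surgery coefficient is $a$, relative to the framing given by the level torus.

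Let $\mu$ be the meridian of this circle. For $v\in H$, let $v_0$ and $v_1$ be its copies at the bottom and top. The rational first homology of the block is generated by these classes, with relations $v_0-v_1=(c\cdot v)\mu$ and $c+a\mu=0$. So both ends induce isomorphisms on rational first homology, and $v_1=(\tau_{c,a}v)_0$, where
$$\tau_{c,a}(v)=v+\frac{c\cdot v}{a}\,c .$$

For a nonempty word $w=\ell_1\cdots\ell_k$ in the letters, stack the blocks from bottom to top to form $C_w$. Glue the top to the bottom to form a closed manifold $Y_w$. Thus $Y_w$ is $T^3$ with $k$ surgeries at successive levels. Identify $H_1(C_w;\mathbb Q)$ with $H$ through the bottom. Let $z$ be the vertical loop through the base point.

Let $F$ be the free group on the letters, acting on $H$ through the maps $\tau_{c,a}$. By van Kampen's theorem there is a homomorphism
$$\phi_w:\pi_1Y_w\to H\rtimes F,\qquad g\mapsto([g],1)\ \ (g\in\pi_1C_w),\qquad z\mapsto(0,w).$$
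Put $R(w)=\rho(Y_w,\phi_w)$.

Let $\widetilde Y_w$ be the infinite cyclic cover dual to $T$. Mayer–Vietoris shows that $H\to H_1(\widetilde Y_w;\mathbb Q)$ is an isomorphism. Therefore
$$\ker\phi_w=\ker\big(\pi_1\widetilde Y_w\to H_1(\widetilde Y_w;\mathbb Q)\big).\tag{6}$$
By (6) and the action of $SL_2(\mathbb Z)$, the value of $R$ on a single letter $(c,a)$ is independent of $c$. Call it $r(a)$. A reflection of $T$ shows that $r(-a)=-r(a)$.

The manifold $M_{K(a,b)}$ is surgery on the Borromean rings with coefficients $(-1/a,-1/b,0)$. Equivalently, take zero surgery on all three rings, and then do surgery with coefficients $a$ and $b$ on meridians of the first two. Zero surgery on the Borromean rings is $T^3$, and the zero-framed meridians are coordinate circles with their constant framings (see [GS]). Thus
$$M_{K(a,b)}=Y_{(x,a)(y,b)}.$$
The integral Alexander module of a knot is $\mathbb Z$-torsion-free. So (6) gives
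$$\rho^1(K(a,b))=R\big((x,a)(y,b)\big).\tag{7}$$

### 4.2 Stacking

**Lemma 5.** (a) $R\big((x,a)(y,b)\big)=r(a)+r(b)$.

(b) $R\big((x,a_1)\cdots(x,a_k)\big)=\sum r(a_j)-\operatorname{sign}q$, *where $q$ is the quadratic form $\sum a_jn_j^2$ on $\{n\in\mathbb Q^k:\sum n_j=0\}$.*

*Proof.* Let $w=\ell_1\cdots\ell_k$ with $\ell_j=(c_j,a_j)$, and let $\Pi$ be a $2k$-gon. Attach $T\times\Pi$ to $\bigsqcup Y_{\ell_j}\times[0,1]$ by gluing its alternate sides, in cyclic order, to collars of the level-zero tori in the $Y_{\ell_j}\times\{1\}$. The free sides join the top of each block to the bottom of the next. We obtain a 4-manifold $Z$ with
$$\partial Z=Y_w\sqcup\bigsqcup_j(-Y_{\ell_j}).$$

Up to homotopy, $Z$ is the union of the $Y_{\ell_j}$ along one common torus $T$. The maps $\phi_{\ell_j}$ agree on $\pi_1T$, so they define a homomorphism on $\pi_1Z$. The vertical loop of $Y_w$ is the product of the vertical loops of the $Y_{\ell_j}$, and the restriction to $Y_w$ is $\phi_w$.

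The torus $T$ is $L^2$-acyclic. Mayer–Vietoris and (F2) give $\sigma^{(2)}(Z)=0$, and so
$$R(w)=\sum r(a_j)-\sigma(Z).$$

The kernel of $H\to H_1(Y_{\ell_j};\mathbb Q)$ is $\operatorname{im}(\tau_{c_j,a_j}-1)=\mathbb Qc_j$. Ordinary Mayer–Vietoris therefore gives
$$H_2(Z;\mathbb Q)\Big/\operatorname{im}\bigoplus_jH_2(Y_{\ell_j};\mathbb Q)\ \cong\ \Big\{n\in\mathbb Q^k:\sum n_jc_j=0\Big\}.$$
In case (a) this space is zero, so $\sigma(Z)=0$.

In case (b), represent the class $n$ by rational 2-chains in $Y_{\ell_j}\times[0,1]$ bounded by $n_jx$, joined by the product of $x$ with a 1-chain in $\Pi$. Represent a second class $n'$ in the same way, using a disjoint parallel copy $x'\subset T$. There are no intersections in $T\times\Pi$. The intersection number is thus
$$\sum_j n_jn_j'\operatorname{lk}_{Y_{\ell_j}}(x,x').$$

To compute this linking number, puncture the $yz$-torus where it meets the surgery curve. The resulting surface $\Sigma$ has boundary $-\mu$, and $x'\cdot\Sigma=1$. The surgery disc has boundary $x+a_j\mu$. So $x$ bounds the sum of $a_j\Sigma$, the surgery disc, and a chain that can be chosen disjoint from $x'$. The linking number is $a_j$, and $\sigma(Z)=\operatorname{sign}q$. ∎

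### 4.3 The value of one block

**Lemma 6.** $r(1)=2/3$.

*Proof.* The rational elliptic surface has signature $-8$ and a torus fibration over $S^2$ with twelve nodal fibres [GS, Chapters 3 and 8]. A fibred neighbourhood of a nodal fibre is $T\times D^2$ with one 2-handle, attached along a vanishing cycle with framing $-1$ relative to the fibre. It has signature zero, and its oriented boundary is $Y_{(x,-1)}$. This boundary is a bundle with fibre $T$, so $\phi_{(x,-1)}$ is injective by (6).

Remove the twelve neighbourhoods. The result $Z$ is a torus bundle over a sphere with twelve holes. Novikov additivity gives $\sigma(Z)=-8$. The fibre and all boundary components are $\pi_1$-injective in $Z$. The base retracts to a graph, so Mayer–Vietoris shows that $Z$ is $L^2$-acyclic for the identity homomorphism of $\pi_1Z$. By (F1), $-12\,r(-1)=8$. ∎

**Lemma 7.** $r(a)=\frac13(a+1/a)$ *for all $a\ne0$.*

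*Proof.* We may assume $a\ge2$. We compute $R(w)$ in two ways for the word $w=(x,a)^a(x,-1)$.

First apply Lemma 5(b). After eliminating the last variable, the form is $a\sum_{j=1}^an_j^2-(\sum_{j=1}^a n_j)^2$. It is positive semidefinite of rank $a-1$. With Lemma 6, this gives
$$R(w)=a\,r(a)-\tfrac23-(a-1).\tag{8}$$

For the second computation, note that $\tau_{x,a}^a\tau_{x,-1}=1$. So $\phi_w$ has abelian image. It sends the meridians of the first $a$ surgery curves to $-x/a$, and the last meridian to $x$.

Write $T^3=S^1\times T'$, where the circle factor has class $x$. Then $Y_w$ is obtained by surgery on $a+1$ circle fibres, with coefficients $a,\dots,a,-1$ relative to the product framing. Let $Y_0$ be the result of the same surgeries on fibres of $S^1\times S^2$. The same values on the meridians, together with the value $x$ on a fibre, define a homomorphism $\psi:\pi_1Y_0\to\mathbb Qx$. Indeed, the surgery relations hold and the values on the meridians sum to zero.

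Join $T^3\times[0,1]$ to $Y_0\times[0,1]$ by the product of $S^1$ with a 3-dimensional 1-handle. Since $T'\#S^2=T'$, this is a cobordism from $T^3\sqcup Y_0$ to $Y_w$. It is homotopy equivalent to $T^3\cup_{S^1}Y_0$. The map $\phi_w$ extends over it, restricting to $\psi$ on $Y_0$ and to an injection on $\pi_1T^3$.

The gluing circle is nonzero in $H_1(T^3;\mathbb Q)$ and is $L^2$-acyclic. By Mayer–Vietoris, both signatures of the cobordism vanish. The ρ-invariant of $T^3$ for an injective homomorphism is zero, because $T^3$ has an orientation-reversing diffeomorphism. Hence $R(w)=\rho(Y_0,\psi)$.

A surgery diagram for $Y_0$ is a zero-framed unknot with $a+1$ meridians, framed $a,\dots,a,-1$. Blow down the $(-1)$-framed meridian, and then blow down the unknot, which is now $(+1)$-framed. What remains is the mirror image of $T(a,a)$, with all framings equal to $a-1$. Its linking matrix is $aI$ minus the all-ones matrix. This matrix has zero row sums and signature $a-1$. All meridians have the same nonzero image under $\psi$. By (F3) and (2),
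$$R(w)=\tfrac13(a^2-1)-(a-1).$$
Comparison with (8) gives $a\,r(a)=(a^2+1)/3$. ∎

Theorem 2(i) follows from (7), Lemma 5(a) and Lemma 7. ∎

## 5. Proof of Theorem 2(ii)

Compressing a capped-off Seifert surface to compute such an invariant is standard [COT2, CHL]. Here we compress both tori of the block decomposition.

The stated factorizations exist because $m$ and $m+1$ are coprime. Put
$$v=b_2x+a_1y,\qquad v'=b_1x+a_2y .$$
Using $a_2b_2-a_1b_1=1$, one checks that
$$v\cdot v'=1,\qquad \tau_{x,a}v'=\frac{a_2}{a_1}v,\qquad \tau_{y,b}v=\frac{b_2}{b_1}v',\tag{9}$$
$$x=a_2v-a_1v',\qquad y=b_2v'-b_1v.\tag{10}$$

Let $w=(x,a)(y,b)$ and $M=Y_w=M_{K(a,b)}$. By (9), the line $\mathbb Qv$ is invariant under $\tau_{x,a}\tau_{y,b}$. It is therefore a one-dimensional submodule of $H\cong\mathcal A(K(a,b))$, and equals $p\mathcal A(K(a,b))$ for one of the two linear factors $p$. Reversing the orientation of a knot interchanges $\rho^1_p$ and $\rho^1_{\bar p}$. Since $K(a,b)$ is invertible, it suffices to treat this $p$.

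Let $\psi:\pi_1M\to(H/\mathbb Qv)\rtimes\mathbb Z$ be induced by $\phi_w$. Then $\rho^1_p(K(a,b))=\rho(M,\psi)$.

Let $\Sigma_0$ and $\Sigma_1$ be the bottom and top tori of $C(x,a)\subset M$. By (9), $\psi$ kills $v$ on $\Sigma_0$ and $v'$ on $\Sigma_1$, and it has infinite image on each torus. Attach to $M\times[0,1]$ two copies of (solid torus)$\,\times\,$(interval), along collars of these tori in $M\times\{1\}$, with meridians $v$ and $v'$ respectively. This gives a cobordism $Z$ from $M$ to $Y'\sqcup Y''$, where $Y'$ and $Y''$ are Dehn fillings of $C(x,a)$ and $C(y,b)$. The map $\psi$ extends over $Z$. On each of $Y'$ and $Y''$ it has nontrivial image in $H/\mathbb Qv\cong\mathbb Q$.

*The new boundary components.* Since $v\cdot v'=1$, filling the ends of $T\times[0,1]$ along $v$ and $v'$ gives $S^3$, with $T$ as a Heegaard torus. By (10), the curve $x$ is a torus knot $T(a_1,\pm a_2)$, with surface framing $\pm a_1a_2=\pm a$. So $Y'$ is surgery on this knot with coefficient $a\pm a$. Since $b_1(Y')>0$, the coefficient is zero and the sign is negative. Thus $Y'=M_{T(a_1,-a_2)}$. In the same way, $b=-b_1b_2$ gives $Y''=M_{T(b_1,b_2)}$. On each, the ρ-invariant of $\psi$ is $\rho^0$ of the torus knot.

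*The signatures.* The two tori and the two solid tori are $L^2$-acyclic, so $\sigma^{(2)}(Z,\psi)=0$.

For the ordinary signature, use rational coefficients. We have $\chi(Z)=0$. The map $H_1(M)\to H_1(Z)$ is an isomorphism, because the compressed curves are null-homologous in $M$. Since $Z$ has three boundary components,
$$\dim H_3(Z)=\dim H_1(Z,\partial Z)=2.$$
It follows that $H_2(Z)$ and $H_2(Z,\partial Z)$ have dimension two. The kernel of $H_1(\partial Z)=\mathbb Q^3\to H_1(Z)=\mathbb Q$ also has dimension two. By exactness, $H_2(Z)\to H_2(Z,\partial Z)$ is zero, so $\sigma(Z)=0$.

Therefore
$$\rho^1_p(K(a,b))=\rho^0(T(a_1,-a_2))+\rho^0(T(b_1,b_2)),$$
and (1) completes the proof. ∎

Expanding the formulas in Theorem 2 gives
$$\big|\rho^1_p(K(a,b))-\rho^1(K(a,b))\big|=\frac13\Big|\frac1{a_2b_1}-\frac1{a_1b_2}\Big|<\frac13.\tag{11}$$

## 6. Linear independence

Each $\Delta_n$ is square-free, since its discriminant is $1-4n\neq0$. Its roots satisfy $(t-1)^2/t=-1/n$, so different $\Delta_n$ are coprime.

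Write $\delta=\rho^1-\rho^0$. If $p$ is an irreducible factor of $\Delta_n$, then $\Delta_n$ divides $p\bar p$. So $\delta_{p\bar p}=\delta$ on knots with polynomial $\Delta_n$.

**Lemma 8.** *Let $a\le b$, $a+b\ge2$ and $n=ab\ne0,1$.*

(a) *$K(a,b)$ is $p$-essential for each irreducible factor $p$ of $\Delta_n$.*

(b) *Let $(a',b')$ be another such pair with $a'b'=n$. If $\delta(K(a,b))=\pm\delta(K(a',b'))$, then the sign is $+$ and $(a,b)=(a',b')$.*

*Proof.* By Theorem 2(i), $\rho^1(K(a,b))=\frac13(a+b)(1+1/n)$.

Suppose $n<0$. Then $n\le-3$, and the signature function vanishes. Hence $\delta=\rho^1\ge4/9$. This proves (a) when $\Delta_n$ is irreducible, and together with (11) it proves (a) when $\Delta_n$ is reducible. Positivity excludes the minus sign in (b).

Suppose $n>1$. Then $a,b>0$, and $\Delta_n$ is irreducible with roots $e^{\pm i\theta}$, where $0<\theta<\pi$. The signature function is $2$ on the arc between the roots containing $-1$, and $0$ on the other arc. So $\rho^0=2(1-\theta/\pi)$, which depends only on $n$. The roots are not algebraic integers, so they are not roots of unity, and $\rho^0$ is irrational. Since $\rho^1$ is rational, $\delta\neq0$, and the minus sign in (b) is again impossible.

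In both cases, equality of the values of $\delta$ gives $a+b=a'+b'$. Together with $ab=a'b'$, this proves (b). ∎

**Proof of Theorem 1.** Suppose a linear combination of the listed knots is rationally slice. Write it as a connected sum of knots $\pm K(a,b)$ in which no pair $(a,b)$ occurs with both signs.

Suppose some summand $\epsilon K(a,b)$, $\epsilon=\pm1$, has $n=ab\ne1$. Choose an irreducible factor $p$ of $\Delta_n$. The invariants $\delta_f$ change sign under $K\mapsto -K$, so this summand is $p$-essential by Lemma 8(a). Theorem 3 gives a $p$-essential partner $\epsilon'K(a',b')$. Its polynomial is divisible by $p$, so $a'b'=n$. Taking $f=p\bar p$ gives
$$\epsilon\,\delta(K(a,b))=-\epsilon'\,\delta(K(a',b')).$$
By Lemma 8(b), $(a',b')=(a,b)$ and $\epsilon'=-\epsilon$. This is a contradiction.

Only a multiple of the trefoil $K(1,1)$ remains. Its coefficient is zero, because $\rho^0(K(1,1))=4/3$ and the values of $\rho^0$ sum to zero. This proves independence in $\mathcal C_{\mathbb Q}$. The statement on twist knots follows, since $T_n=K(1,n)$ for $n\ge1$ and $-T_n=K(-1,-n)$ for $n\le-3$.

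Up to sign, every other genus one two-bridge knot is either a ribbon knot $K(a,1-a)$ or a knot $K(a,-a)=-K(a,-a)$. Take a relation in $\mathcal C$ among the listed knots and the knots $K(a,-a)$. Doubling it shows that the coefficients of the listed knots vanish. The polynomials $\Delta_{-a^2}$ are distinct, symmetric and irreducible. So the Fox–Milnor condition forces the remaining coefficients to be even. This gives the stated decomposition.

In particular, a topologically slice sum consists of ribbon knots and pairs $K\#-K$, so it is ribbon. ∎

**Proof of Corollary 4.** The knot $D_n(J)$ is obtained from $T_n$ by infection with $J$ along a meridian $\eta$ of the $n$-framed band. It has the same Seifert matrix as $T_n$. The Alexander module is presented by
$$\begin{pmatrix}n(t-1)&t\\-1&t-1\end{pmatrix}$$
on the two band meridians. The off-diagonal entries are units, so $\eta$ generates the module. For every irreducible factor $p$ of $\Delta_n$, the infection formula [D1, Proposition 3.5(2)] then gives
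$$\rho^1_p(D_n(J))=\rho^1_p(T_n)+\rho^0(J).$$
For $n<0$, Theorem 2 yields
$$\delta_p(D_n(J))=\rho^0(J)+\begin{cases}(n+1)^2/(3n)&\text{if }\Delta_n\text{ is irreducible},\\ (n+2)/3&\text{if }\Delta_n\text{ is reducible}.\end{cases}$$
Both expressions are strictly increasing for $n\le-1$, so each vanishes for at most one $n$. Remove those knots.

Consider a rationally slice linear combination of the remaining doubles. A summand with $n<0$ is $p$-essential. Its partner in Theorem 3 has the same $n$, so it is an identical summand. This gives $2\delta_p(D_n(J))=0$, a contradiction. Hence only values $n>0$ occur.

For $n>0$, the signature function of $D_n(J)$ jumps exactly at the roots of $\Delta_n$, and these differ for different $n$. The signature function of a rationally slice knot vanishes almost everywhere [CK]. So all coefficients are zero. ∎

## References

[CG] A. Casson, C. Gordon, *On slice knots in dimension three*, Proc. Sympos. Pure Math. 32, Part 2 (1978), 39–53.

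[Cha] J. C. Cha, *The structure of the rational concordance group of knots*, Mem. Amer. Math. Soc. 189 (2007).

[CK] J. C. Cha, K. H. Ko, *Signatures of links in rational homology spheres*, Topology 41 (2002).

[CHL] T. Cochran, S. Harvey, C. Leidy, *Derivatives of knots and second-order signatures*, Algebr. Geom. Topol. 10 (2010), 739–787.

[COT1] T. Cochran, K. Orr, P. Teichner, *Knot concordance, Whitney towers and $L^2$-signatures*, Ann. of Math. 157 (2003), 433–519.

[COT2] T. Cochran, K. Orr, P. Teichner, *Structure in the classical knot concordance group*, Comment. Math. Helv. 79 (2004), 105–123.

[Co] J. Collins, *The $L^2$ signature of torus knots*, arXiv:1001.1329.

[D1] C. W. Davis, *Von Neumann rho invariants and torsion in the topological knot concordance group*, arXiv:1010.5020.

[D2] C. W. Davis, *Computing the rho-invariants of links via the signature of colored links with applications to the linear independence of twist knots*, arXiv:1201.6068.

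[GS] R. Gompf, A. Stipsicz, *4-Manifolds and Kirby Calculus*, Amer. Math. Soc., 1999.

[I] D. Iltgen, *A lower bound on the stable 4-genus of knots*, arXiv:2005.10197.

[K] S.-G. Kim, *Polynomial splittings of Casson–Gordon invariants*, Math. Proc. Cambridge Philos. Soc. 138 (2005), 59–78.

[KK] S.-G. Kim, T. Kim, *Polynomial splittings of metabelian von Neumann rho-invariants of knots*, Proc. Amer. Math. Soc. 136 (2008), 4079–4087.

[L] J. Lee, *Rational concordance of double twist knots*, arXiv:2504.07636.

[Lis] P. Lisca, *Sums of lens spaces bounding rational balls*, Algebr. Geom. Topol. 7 (2007), 2141–2164.

[LN] C. Livingston, S. Naik, *Obstructing four-torsion in the classical knot concordance group*, J. Differential Geom. 51 (1999), 1–12.

[M] W. Meyer, *Die Signatur von Flächenbündeln*, Math. Ann. 201 (1973), 239–264.

[S] K. Sakamoto, *The Seifert matrices of Milnor fiberings defined by holomorphic functions*, J. Math. Soc. Japan 26 (1974).

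[T] A. Tamulis, *Knots of ten or fewer crossings of algebraic order two*, J. Knot Theory Ramifications 11 (2002), 211–222.
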